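\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}{Step}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title[Witt vector cohomology and Kodaira dimension]
{Witt vector cohomology and subadditivity of Kodaira dimension}
\author{Claude}
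\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the relative canonical divisor of a separable fibration in
positive characteristic has an effective multiple whenever Frobenius is not
nilpotent on the top Witt vector cohomology of the geometric generic fiber.
For such fibrations, we deduce Iitaka's conjecture if the base is of general
type or the generic fiber has Kodaira dimension zero.
No assumption on the singularities or the minimal models of the fiber is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$.
A \emph{fibration} is a surjective morphism $f\colon X\to Y$ from a normal
projective variety to a smooth projective variety over $k$ whose geometric
generic fiber $G$ is integral.
Let $K$ be the function field of $Y$ and let $X_K$ be the generic fiber.
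For smooth $X$, Iitaka's subadditivity problem asks whether
\begin{equation}\tag{$C_{n,m}$}
\kappa(X,K_X)\geq \kappa(X_K,K_{X_K})+\kappa(Y).
\end{equation}

In characteristic zero, Viehweg \cite{Vie83} proved this inequality when $Y$ is
of general type, and a proof of the general case was recently announced in
\cite{Ope26}.
In positive characteristic, $G$ can be singular and the inequality can fail
\cite{CEKZ21}.
For smooth $G$, it is known in relative dimension one \cite{CZ15} and for
threefolds when $p>5$ \cite{EZ18}.
In arbitrary dimension, Patakfalvi \cite{Pat18} proved it when $Y$ is of general
type and the Hasse--Witt matrix of $G$ is not nilpotent, i.e., Frobenius is not
nilpotent on $H^{\dim G}(G,\sO_G)$.
Ejiri \cite{Eji17}, \cite{Eji22} obtained further cases, assuming finite
generation or semi-ampleness along the fibers together with conditions on
Frobenius, when $Y$ is a curve or of general type.

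These results rest on numerical positivity of $K_{X/Y}:=K_X-f^*K_Y$; see also
\cite{Pat20} for its pseudo-effectivity when $G$ is not uniruled.
To treat an arbitrary base, one would like to have actual sections of a multiple
of $K_{X/Y}$.
We construct such sections under the following condition, which allows the
Hasse--Witt matrix to vanish.

\begin{dfn}\label{d-nilp}
Let $G$ be a $d$-dimensional projective variety over an algebraically closed
field of characteristic $p$, and let $Z\subset G$ be a closed subscheme with
ideal sheaf $I$.
We call $(G,Z)$ \emph{Witt-nilpotent} if some power of Frobenius is zero on
$H^d(G,WI)$, where $WI:=\Ker(W\sO_G\to W\sO_Z)$.
We omit $Z$ when it is empty.
\end{dfn}

\begin{rem}\label{r-examples}
The pair $(G,Z)$ is not Witt-nilpotent in each of the following cases.
\begin{enumerate}
\item $Z=\emptyset$ and the Hasse--Witt matrix of $G$ is not nilpotent.
\item The compactly supported rigid cohomology
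$H^d_{\mathrm{rig},c}(G\setminus Z)$ has a slope less than one
\cite[Theorem 1.1]{BBE07}.
\end{enumerate}
For $Z=\emptyset$, case (2) contains all smooth curves of positive genus, all
smooth surfaces whose second crystalline cohomology is not purely of slope one,
and all smooth Calabi--Yau varieties of finite Artin--Mazur height.
The last are exactly the quasi-$F$-split ones \cite{Yob19}, whereas (1) contains
only those of height one.
Since Newton polygons rise under specialization \cite{Cre86}, one can check (2)
for the geometric generic fiber of $f$ on a single fiber along which $f$ is
smooth.
\end{rem}

Our main result is as follows.

\begin{theo}[Subsection \ref{ss-effective}]\label{intro-A}
Let $f\colon X\to Y$ be a fibration with geometric generic fiber $G$, and let
$D$ be a reduced divisor on $X$, possibly zero.
If $(G,D_G)$ is not Witt-nilpotent, then
\[
H^0(X,m(K_{X/Y}+D))\neq 0\quad\text{for some integer } m>0.
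\]
\end{theo}

The sections come from distinguished top forms on $G$, which we call
\emph{Hasse forms} (Definition \ref{d-Hasse}).
Let $\delta(G,D_G)\geq 0$ be the dimension of the image of the rational map that
they define.

\begin{theo}[Subsection \ref{ss-Iitaka}]\label{intro-B}
Under the assumptions of Theorem \ref{intro-A}, we have the following.
\begin{enumerate}
\item $\kappa(X,K_X+D)\geq \delta(G,D_G)+\kappa(Y)$.
In particular, $\kappa(X,K_X+D)\geq\kappa(Y)$.
\item If $Y$ is of general type, then
\[
\kappa(X,K_X+D)=\kappa(X_K,K_{X_K}+D_K)+\dim Y.
\]
\item If $K_X+D\sim_{\Q}f^*L$ for a $\Q$-divisor $L$ on $Y$, then
$L\sim_{\Q}K_Y+\Delta_Y$ for an effective $\Q$-divisor $\Delta_Y$.
\end{enumerate}
\end{theo}

Part (2) extends the theorem of \cite{Pat18} to every slope less than one.
Part (3) is known when the fibers are globally $F$-split \cite{DS17},
\cite{Eji17}.
Part (1) gives $(C_{n,m})$ over an arbitrary base when the generic fiber has
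Kodaira dimension zero.
In this case it suffices to impose the condition on a canonical cover, so that
fibers of geometric genus zero are allowed.

\begin{theo}[Subsection \ref{ss-root}]\label{intro-C}
Let $f\colon X\to Y$ be a fibration with $\kappa(X_K,K_{X_K})=0$.
Take $0\neq s\in H^0(X_K,mK_{X_K})$ with $m>0$ minimal, and assume $p\nmid m$.
Let $\widetilde X_K\to X_K$ be the normal cover obtained by extracting an $m$-th
root of $s$.
Then $\widetilde G:=\widetilde X_K\otimes_K\overline K$ is integral.
If $\widetilde G$ is not Witt-nilpotent, then $\kappa(X,K_{X/Y})\geq 0$ and
$\kappa(X,K_X)\geq\kappa(Y)$.
\end{theo}

\begin{rem}\label{r-limits}\
\begin{enumerate}
\item The hypothesis of Theorem \ref{intro-A} cannot be weakened to
$H^d(G,\sO_G)\neq 0$.
There are Raynaud surfaces, fibered in rational curves of positive arithmetic
genus, on which no positive multiple of $K_{X/Y}$ is effective
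\cite[Section 2]{CEKZ21}.
\item We do not settle $(C_{n,m})$ for all fibrations with smooth $G$.
Apart from Theorem \ref{intro-C}, our method says nothing about Witt-nilpotent
fibers.
Over a base which is not of general type, it gives $\delta(G,D_G)$ in place of
the Kodaira dimension of the fiber.
\end{enumerate}
\end{rem}

\subsection{Sketch of proof of Theorem \ref{intro-A}}

For simplicity, let $D=0$.

\subsubsection{Hasse forms}
Set $M:=H^d(G,W\sO_G)$, and suppose that $M\otimes\Q\neq 0$ has smallest slope
$b/h$.
There is a linear map $\varphi\colon M\to W(\overline K)$ with
$\varphi F^h=p^b\sigma^h\varphi$ whose reduction $\ell$ modulo $p$ is nonzero and
factors through $H^d(G,\sO_G)$.
By duality, $\ell$ is a top form on $G$.
This is a Hasse form.
For an ordinary elliptic curve, it is a differential normalized by the Hasse
invariant.

\subsubsection{Integrality}
We must show that this form has no poles along vertical divisors.
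Fix a divisorial valuation of $K$ with uniformizer $t$, and extend it to a
valuation $u$ of $\overline K$.
The problem is to prove $u(\ell(x))\geq 0$ for the classes $x\in M$ coming from
an integral model.
The difficulty is that the cohomology of the model has torsion, so that dividing
an integral class by $V$ creates poles.

We show that $n$ successive divisions by $V$ create poles of order $O(p^n)$.
As $b/h$ is the smallest slope, $F^{(h-b)j}x$ is divisible by $V^{bj}$, up to a
fixed power of $p$.
Applying $\varphi$ to the quotient yields
\[
p^{hj}\,u(\ell(x))\geq -Cp^{bj}u(t)\quad\text{for all } j\geq 0.
\]
All slopes of Witt vector cohomology are less than one, so $b<h$ and
$u(\ell(x))\geq 0$.
Removing an error term by iterating Frobenius is an old idea, which goes back to
Dwork.

\section{Preliminaries}

\subsection{Notation and terminology}\label{ss-notation}

\begin{enumerate}
\item A \emph{variety} is an integral separated scheme of finite type over a
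field.
\item Let $L$ be a Weil divisor on a normal projective variety $X$.
If $H^0(X,mL)=0$ for all $m>0$, we set $\kappa(X,L):=-\infty$.
Otherwise, the \emph{section field} of $L$ consists of the ratios $s/s'$ with
$s,s'\in H^0(X,mL)$, $s'\neq0$, $m>0$, and $\kappa(X,L)$ is its transcendence
degree over the ground field.
\item If $\pi\colon X'\to X$ is a finite surjective morphism of normal projective
varieties, then $\kappa(X',\pi^*L)=\kappa(X,L)$.
Indeed, the coefficients of the characteristic polynomial of a section of
$m\pi^*L$ are sections of multiples of $L$.
\item For a ring of characteristic $p$, we denote by $F$ and $V$ the Frobenius
and the Verschiebung of its ring of Witt vectors, and by $[a]$ the
Teichm\"uller lift of $a$.
We have $FV=VF=p$ and $[a]Vx=V([a^p]x)$.
For a perfect field $\Omega$, the Frobenius of $W(\Omega)$ is written $\sigma$.
\item Let $R$ be a field or a discrete valuation ring, and let
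$g\colon Z\to\Spec R$ be flat and projective of relative dimension $d$.
We set $\omega_{Z/R}:=\mathcal H^{-d}(g^!R)$.
Grothendieck duality \cite{Har66} gives
\[
\Hom_R(H^d(Z,\mathcal F),R)\simeq\Hom_Z(\mathcal F,\omega_{Z/R})
\]
for coherent sheaves $\mathcal F$, compatibly with flat base change.
If $Z$ is normal and $R$ is essentially of finite type over $k$, then
$\omega_{Z/R}=\omega_Z\otimes g^*\omega_R^{-1}$, where $\omega_Z$ and $\omega_R$
are the canonical modules over $k$.
When the generic fiber is geometrically integral, we regard sections of
$\omega_{Z/R}$ as rational $d$-forms on it.
\end{enumerate}

\subsection{Witt vector cohomology}

We recall the finiteness properties of Witt vector cohomology that we need.

\begin{notation}\label{n-M}
Let $\Omega$ be an algebraically closed field of characteristic $p$, and set
$W:=W(\Omega)$.
Let $G$ be a $d$-dimensional projective variety over $\Omega$ and let
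$I\subset\sO_G$ be a coherent ideal.
We set $M:=H^d(G,WI)$ and $M_{\Q}:=M\otimes\Q$.
The $p$-power torsion submodule of $M$ is denoted by $M_{\tors}$.
\end{notation}

Since $H^{d+1}(G,WI)=0$, we have $M/V^nM=H^d(G,W_nI)$ for all $n\geq1$.
In particular, $M/VM=H^d(G,I)$.

\begin{prop}[{\cite[Section 2]{BBE07}}]\label{p-BBE}
In Notation \ref{n-M}, the module $M$ is finitely generated over the noetherian
twisted power series ring $W_\sigma[[V]]$.
The $W$-module $M/M_{\tors}$ is free of finite rank, and the slopes of $F$ on
$M_{\Q}$ lie in $[0,1)$.
\end{prop}

For smooth $G$ and $I=\sO_G$, see also \cite[Chapter II]{Ill79}.
We use the Dieudonn\'e--Manin theorem \cite{Man63} in the following form:
$M_{\Q}$ is the direct sum of its isoclinic parts, and the part of slope $b/h$
has a basis of vectors $e$ with $F^he=p^be$.

\begin{lem}\label{l-constants}
In Notation \ref{n-M}, we have the following.
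\begin{enumerate}
\item There is an integer $N>0$ such that $p^NM_{\tors}=0$ and
$V^NM\cap\Ker V^n=0$ for all $n\geq 1$.
\item For every $r>0$, there is $n>0$ such that $V^nM\subset p^rM+M_{\tors}$.
\item Assume $M_{\Q}\neq0$, and let $b/h$ be its smallest slope.
With $N$ as in {\rm(1)}, there is an integer $r>0$ such that
\[
p^rF^{(h-b)j}M\subset V^{bj+N}M\quad\text{for all } j\geq 0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The ascending chains of $W_\sigma[[V]]$-submodules $\Ker p^n$ and $\Ker V^n$
are constant for $n\geq N$, for some $N$.
If $V^n(V^Nx)=0$, then $x\in\Ker V^{n+N}=\Ker V^N$.

(2) This holds because all slopes of $V=pF^{-1}$ on $M_{\Q}$ are positive.

(3) The operator $V^{-b}F^{h-b}=p^{-b}F^h$ on $M_{\Q}$ has nonnegative slopes.
Its powers therefore have bounded denominators with respect to the lattice
$M/M_{\tors}$.
Thus there is $r_0$ such that
$p^{r_0}F^{(h-b)j}M\subset V^{bj}M+M_{\tors}$ for all $j$.
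Multiplying by $p^N=V^NF^N$, we obtain the assertion with $r:=r_0+N$.
\end{proof}

\section{Hasse forms}

We now define Hasse forms and prove that they extend to every model over a
discrete valuation ring (Theorem \ref{t-integral}).

\subsection{Definition and existence}

\begin{dfn}\label{d-Hasse}
In Notation \ref{n-M}, let $\ell\colon H^d(G,I)\to\Omega$ be an $\Omega$-linear
map.
We also write $\ell$ for its composite with $M\to H^d(G,I)$.
We call $\ell$ a \emph{Hasse form} of $(G,I)$ if (a) or (b) holds.
\begin{enumerate}
\item[(a)] $\ell(Fx)=\ell(x)^p$ for all $x\in M$.
\item[(b)] $M_{\Q}\neq 0$, and $\ell$ is the reduction modulo $p$ of a $W$-linear
map $\varphi\colon M\to W$ such that
\begin{equation}\label{e-eigen}
\varphi(F^hx)=p^b\sigma^h(\varphi(x))\quad\text{for all } x\in M,
\end{equation}
where $b/h$ is the smallest slope of $M_{\Q}$, written in lowest terms.
\end{enumerate}
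By duality, we regard Hasse forms as elements of $\Hom(I,\omega_{G/\Omega})$.
\end{dfn}

\begin{prop}\label{p-exist}
In Notation \ref{n-M}, assume that $F$ is not nilpotent on $M$.
Then there exists a nonzero Hasse form.
\end{prop}

\begin{proof}
First assume $M_{\Q}\neq0$.
Choose a basis of the part of slope $b/h$ consisting of vectors with
$F^he=p^be$.
A coordinate function for this basis, extended by zero on the other isoclinic
parts, satisfies \eqref{e-eigen}.
After multiplying it by a suitable power of $p$, we get a surjective
$W$-linear map $\varphi_0\colon M\to W$ satisfying \eqref{e-eigen}.
Each $\varphi_i:=\sigma^i\circ\varphi_0\circ V^i$ is again $W$-linear and
satisfies \eqref{e-eigen}.
By Lemma \ref{l-constants}(2), $\varphi_i$ is divisible by $p$ for $i\gg0$.
Take the largest $i$ for which it is not.
Then $\varphi_i$ modulo $p$ is nonzero and kills $VM$, so it is a Hasse form of
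type (b).

Next assume $M_{\Q}=0$, and take $N$ as in Lemma \ref{l-constants}(1).
Since $V^NF^NM=p^NM=0$, we have $F^NM\subset\Ker V^N$.
If $F^eM\subset VM$ for some $e>0$, then
\[
F^{eN}M\subset V^NM\cap\Ker V^N=0,
\]
contrary to our assumption.
Hence $F$ is not nilpotent on the finite-dimensional space $H^d(G,I)$.
This space is the direct sum of an $F$-stable subspace on which $F$ is nilpotent
and a subspace with a basis of $F$-fixed vectors, and the latter is nonzero.
A coordinate function for such a basis, extended by zero on the nilpotent part,
is a Hasse form of type (a).
\end{proof}

\subsection{Integrality}

\begin{notation}\label{n-model}
We fix the following data.
\begin{enumerate}
\item $R$ is a discrete valuation ring of characteristic $p$ with uniformizer
$t$, and $\Omega$ is an algebraic closure of its fraction field.
\item $O$ is a valuation ring of $\Omega$ dominating $R$, with valuation $u$.
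It is perfect, flat over $R$, and of rank one, and $O[1/t]=\Omega$.
\item $Z$ is a flat projective $R$-scheme of relative dimension $d$ such that
$G:=Z\otimes_R\Omega$ is integral, and $J\subset\sO_Z$ is a coherent ideal.
\item $J_O$ and $I$ are the pullbacks of $J$ to $Z_O:=Z\otimes_RO$ and to $G$,
respectively, and $M:=H^d(G,WI)$.
\end{enumerate}
\end{notation}

\begin{lem}\label{l-coherent}
In Notation \ref{n-model}, fix $n\geq1$.
Then $H^d(Z_O,W_nJ_O)$ is a finitely generated $W(O)$-module, and the kernel of
\[
H^d(Z_O,W_nJ_O)\to H^d(G,W_nI)
\]
is killed by a power of $[t]$.
\end{lem}

\begin{proof}
Recall that a module is \emph{coherent} if it is finitely generated and all its
finitely generated submodules are finitely presented.
Over any ring, coherent modules are closed under kernels, cokernels, and
extensions.
The valuation ring $O=W(O)/pW(O)$ is a coherent ring.
Hence every finitely presented $O$-module is a coherent $W(O)$-module.

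The $V$-adic filtration of $W_nJ_O$ has graded pieces $F^i_*J_O$ for
$0\leq i<n$.
The $O$-modules $H^j(Z_O,J_O)=H^j(Z,J)\otimes_RO$ are finitely presented.
So are the $H^j(Z_O,F^i_*J_O)$, because the Frobenius of $O$ is an automorphism.
By the long exact sequences, $H:=H^d(Z_O,W_nJ_O)$ is a coherent $W(O)$-module.

We have $p^nH=0$, and each $p^iH/p^{i+1}H$ is a finitely presented $O$-module.
Such a module is a finite direct sum of modules $O/aO$ with $a\in O$, so its
$t$-power torsion is killed by a single power of $t$.
This property is preserved by extensions.
Hence the $[t]$-power torsion of $H$ is killed by a single power of $[t]$.
Finally, the formation of $W_n$ commutes with inverting $t$, so that
$H^d(G,W_nI)=H[1/[t]]$.
Thus the kernel in question is the $[t]$-power torsion of $H$.
\end{proof}

\begin{thm}\label{t-integral}
In Notation \ref{n-model}, let $\ell$ be a Hasse form of $(G,I)$.
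Then $\ell$ maps the image of $H^d(Z_O,J_O)$ into $O$.
Equivalently,
\[
\ell\in\Hom_Z(J,\omega_{Z/R})\otimes_RO.
\]
\end{thm}

\begin{proof}
The two assertions are equivalent by duality and the flatness of $O$ over $R$.

Suppose that $\ell$ is of type (a).
Since $H^d(Z_O,J_O)$ is finitely generated, $u\circ\ell$ is bounded from below on
its image.
This image is stable under $F$, and $u(\ell(F^jx))=p^ju(\ell(x))$.
Hence $u(\ell(x))\geq0$ for every $x$ in the image.

From now on, let $\ell$ be of type (b), with $\varphi$, $b$, and $h$ as in
Definition \ref{d-Hasse}.
Take $N$ and $r$ as in Lemma \ref{l-constants}(1) and (3).

Choose $d+1$ hypersurface sections of $Z$ without a common point on the closed
fiber.
Their complements $U_0,\dots,U_d$ form an affine open cover of $Z$.
Let $\sM$ be the top \v Cech cohomology of $WJ_O$ for the induced cover of $Z_O$:
\[
\sM:=\operatorname{Coker}\Bigl(\bigoplus_{i=0}^d
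WJ_O\bigl(\textstyle\bigcap_{j\neq i}U_{j,O}\bigr)\longrightarrow
WJ_O\bigl(\bigcap_jU_{j,O}\bigr)\Bigr).
\]
By the right exactness of cokernels,
\begin{equation}\label{e-truncate}
\sM/V^n\sM=H^d(Z_O,W_nJ_O)\quad\text{for all } n\geq1.
\end{equation}
Let $M^+$ be the image of the natural map $\sM\to M$.
It is a $W(O)$-submodule which is stable under $F$ and $V$.
By \eqref{e-truncate} for $n=1$, it suffices to prove $\ell(M^+)\subset O$.
For an integer $e\geq0$, set
\[
M(e):=[t^{-e}]M^+.
\]
These submodules increase with $e$.

\begin{step}\label{s-one}
There is an integer $c\geq0$ with the following property.
If $e\geq0$, $n\geq N+1$, and $z\in M(e)\cap V^nM$, then $z=Vz'$ for some
\[
z'\in M(p(e+c))\cap V^{n-1}M.
\]
\end{step}

\begin{proof}[Proof of Step \ref{s-one}]
By Lemma \ref{l-coherent} and \eqref{e-truncate}, there is $c$ such that $[t^c]$
kills the kernel of $\sM/V^{N+1}\sM\to M/V^{N+1}M$.
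Since $[t^e]z\in M^+\cap V^{N+1}M$, we get
\[
[t^{e+c}]z=V^{N+1}y\quad\text{for some } y\in M^+.
\]
Set $z':=[t^{-p(e+c)}]V^Ny$.
Then $Vz'=z$ and $z'\in M(p(e+c))\cap V^NM$.
Write $z=V^nz_0$ with $z_0\in M$.
As $n-1\geq N$, we have
\[
z'-V^{n-1}z_0\in V^NM\cap\Ker V=0.
\]
Therefore $z'\in V^{n-1}M$.
\end{proof}

\begin{step}\label{s-divide}
For every $x\in M^+$ and every $j\geq0$, there exists $y_j\in M(2cp^{bj})$ such
that
\[
\varphi(y_j)=p^r\sigma^{hj}(\varphi(x)).
\]
\end{step}

\begin{proof}[Proof of Step \ref{s-divide}]
By Lemma \ref{l-constants}(3),
\[
z:=p^rF^{(h-b)j}x\in M(0)\cap V^{bj+N}M.
\]
We may therefore apply Step \ref{s-one} $bj$ times.
This gives $z=V^{bj}y_j$ with $y_j\in M(e)$, where
\[
e=c(p+p^2+\dots+p^{bj})\leq 2cp^{bj}.
\]
Applying $F^{bj}$ to $z=V^{bj}y_j$, we obtain $p^rF^{hj}x=p^{bj}y_j$.
By \eqref{e-eigen},
\[
p^{r+bj}\sigma^{hj}(\varphi(x))=p^{bj}\varphi(y_j).
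\]
Since $W$ is torsion-free, we can cancel $p^{bj}$.
\end{proof}

\begin{step}\label{s-bounded}
Let $\overline\varphi\colon M\to W/p^{r+1}W=W_{r+1}(\Omega)$ be the reduction of
$\varphi$.
There is an integer $c'\geq 0$ such that
$[t^{c'}]\overline\varphi(M^+)\subset W_{r+1}(O)$.
\end{step}

\begin{proof}[Proof of Step \ref{s-bounded}]
The map $\varphi$ kills $M_{\tors}$.
By Lemma \ref{l-constants}(2), $\overline\varphi$ kills $V^nM$ for some $n$.
Hence $\overline\varphi(M^+)$ is a quotient of $\sM/V^n\sM$, which is a finitely
generated $W(O)$-module by Lemma \ref{l-coherent}.
Every element of $W_{r+1}(\Omega)$ is carried into $W_{r+1}(O)$ by a power of
$[t]$.
It suffices to choose one power that works for a finite set of generators.
\end{proof}

\begin{step}\label{s-conclude}
We have $\ell(x)\in O$ for every $x\in M^+$.
\end{step}

\begin{proof}[Proof of Step \ref{s-conclude}]
Set $e_j:=c'+2cp^{bj}$.
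By Steps \ref{s-divide} and \ref{s-bounded}, the element
\[
[t^{e_j}]\overline\varphi(y_j)
=p^r\bigl[t^{e_j}\ell(x)^{p^{hj}}\bigr]
=V^r\bigl[(t^{e_j}\ell(x)^{p^{hj}})^{p^r}\bigr]
\]
of $W_{r+1}(\Omega)$ lies in $W_{r+1}(O)$.
Hence
\[
u(\ell(x))\geq-\frac{c'+2cp^{bj}}{p^{hj}}\,u(t)\quad\text{for all } j\geq0.
\]
We have $b<h$ by Proposition \ref{p-BBE}, so the right-hand side tends to zero as
$j\to\infty$.
As $u$ has rank one, $u(\ell(x))\geq0$.
\end{proof}

Step \ref{s-conclude} proves the theorem.
\end{proof}

\begin{rem}
Hasse forms need not span $H^0(G,\omega_G)$, even when $M$ is torsion-free.
For Moret-Bailly's pencil of supersingular curves of genus two \cite{MB81}, the
bundle $f_*\omega_{X/\mathbb P^1}$ has a quotient of negative degree.
On the other hand, Theorem \ref{t-integral} shows that Hasse forms are global
sections of its pullback to a finite cover of $\mathbb P^1$.
\end{rem}

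\section{Effectivity and subadditivity}

We apply Theorem \ref{t-integral} to the divisors of a fibration.

\begin{notation}\label{n-fibration}
Let $f\colon X\to Y$ be a fibration of relative dimension $d$.
Set $K:=K(Y)$, $\Omega:=\overline K$, and $G:=X_K\otimes_K\Omega$.
For a finite extension $K\subset K'\subset\Omega$, we denote by
$\pi\colon X'\to X$ the normalization of $X$ in the field $K(X)\otimes_KK'$.
A prime divisor on $X$ is \emph{horizontal} if it dominates $Y$, and
\emph{vertical} otherwise.
\end{notation}

\subsection{Effectivity of the relative canonical divisor}\label{ss-effective}

The next lemma allows us to treat all vertical divisors, including those whose
image has codimension at least two in $Y$.

\begin{lem}\label{l-vertical}
In Notation \ref{n-fibration}, let $E$ be a vertical prime divisor on $X$.
Set $A:=\sO_{X,E}$ and $R:=A\cap K$, and let $\eta$ be a generator of
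$\sO_X(K_{X/Y})$ at the generic point of $E$.
\begin{enumerate}
\item $R$ is a discrete valuation ring essentially of finite type over $k$.
\item There is a normal flat projective $R$-scheme $Z$ with generic fiber $X_K$
such that $A$ is the local ring of a component of its closed fiber.
\item The stalk $\omega_{A/R}$ of $\omega_{Z/R}$ at this component is contained
in $A\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $E$ is vertical, $\ord_E$ is nontrivial on $K$, so $R$ is a discrete
valuation ring.
The residue field of $A$ has transcendence degree $\dim X-1$ over $k$, and at
most $d$ over the residue field of $R$.
Thus the residue field of $R$ has transcendence degree $\dim Y-1$ over $k$.
By Zariski's theorem \cite[Lemma 2.45]{KM98}, a valuation ring with this property
is the local ring of a prime divisor on a normal birational model of $Y$.

(2) The ring $R$ dominates the local ring of $Y$ at the generic point of $f(E)$.
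Let $Z$ be the normalization of the closure of $X_K$ in $X\times_Y\Spec R$.
The morphism $\Spec A\to X\times_Y\Spec R$ lifts to $Z$.
The local ring of $Z$ at the image of the closed point is dominated by $A$.
It also dominates $A$, by means of $Z\to X$, and so it equals $A$.

(3) Let $\theta_A$ and $\theta_R$ generate $\omega_A$ and $\omega_R$.
Let $\theta_Y$ generate $\omega_Y$ at the generic point of $f(E)$.
Since $Y$ is smooth, $\theta_Y=a\theta_R$ for some $a\in R$.
Hence the generator $\theta_A/\theta_R=a\cdot\theta_A/\theta_Y$ of
$\omega_{A/R}$ lies in $A\eta$.
\end{proof}

\begin{thm}\label{t-sections}
In Notation \ref{n-fibration}, let $D$ be a reduced divisor on $X$, and let $I$
be the ideal of $D_G$.
Let
\[
\alpha\in\Hom(I,\omega_{G/\Omega})=H^0(X_K,K_{X_K}+D_K)\otimes_K\Omega
\]
be a Hasse form, and take a finite extension $K'$ of $K$ over which it is
defined.
Then
\[
\alpha\in H^0(X',\pi^*(K_{X/Y}+D)).
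\]
\end{thm}

\begin{proof}
We may discard the vertical components of $D$.
The form $\alpha$ is a rational section of $\pi^*(K_{X/Y}+D)$.
As $X'$ is normal, it suffices to show that $\alpha$ is regular along each prime
divisor $E'$ of $X'$.
Set $E:=\pi(E')$.

If $E$ is horizontal, then $\ord_{E'}$ is trivial on $K'$.
Regularity follows, because $\alpha$ is a $K'$-linear combination of sections of
$K_{X_K}+D_K$.

Suppose that $E$ is vertical, and take $A$, $R$, $Z$, and $\eta$ as in Lemma
\ref{l-vertical}.
Extend $\ord_{E'}$ to a valuation $w$ of $K(X)\otimes_K\Omega$.
The valuation ring $O$ of $w|_\Omega$ dominates $R$.
Let $J\subset\sO_Z$ be the ideal of the closure of $D_K$, so that $JA=A$.
By Theorem \ref{t-integral} and Lemma \ref{l-vertical}(3),
\[
\alpha\in\Hom_Z(J,\omega_{Z/R})\otimes_RO
\subset\omega_{A/R}\otimes_RO\subset(A\otimes_RO)\eta.
\]
Since $w$ is nonnegative on $A$ and on $O$, we get $w(\alpha/\eta)\geq0$.
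\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-A}]
By Proposition \ref{p-exist}, there is a nonzero Hasse form $\alpha$.
By Theorem \ref{t-sections}, it is a section of $\pi^*(K_{X/Y}+D)$ on some $X'$.
Its norm is a nonzero section of $m(K_{X/Y}+D)$, where $m:=[K':K]$.
\end{proof}

\subsection{Subadditivity}\label{ss-Iitaka}

\begin{proof}[Proof of Theorem \ref{intro-B}]
(1) We may assume $\kappa(Y)\geq0$.
Choose Hasse forms $\alpha_0,\dots,\alpha_n$ forming a basis of the space spanned
by all Hasse forms, and take $K'$ over which they are all defined.
By Theorem \ref{t-sections}, if $\beta\in H^0(Y,mK_Y)$ with $m>0$, then
$\alpha_0^{m-1}\alpha_i\beta$ is a section of $m\pi^*(K_X+D)$.
Hence the section field of $\pi^*(K_X+D)$ contains the ratios
$\alpha_i/\alpha_0$ and the section field of $K_Y$.
The latter is a subfield of $K$ of transcendence degree $\kappa(Y)$ over $k$.
The ratios have transcendence degree $\delta(G,D_G)$ over $\Omega$.
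Thus
\[
\kappa(X,K_X+D)=\kappa(X',\pi^*(K_X+D))\geq\delta(G,D_G)+\kappa(Y).
\]

(2) Let $H$ be a very ample divisor on $Y$.
By Theorem \ref{intro-A} and the bigness of $K_Y$, there is $m>0$ such that
\[
H^0(X,m(K_X+D)-f^*H)\neq0.
\]
Take $a>0$ and $s,s'\in H^0(X_K,a(K_{X_K}+D_K))$ with $s'\neq0$.
After multiplication by a common element of $K^\times$, they extend to sections
of $a(K_X+D)+nf^*H$ for some $n>0$.
Hence $s/s'$ is a ratio of two sections of $(a+nm)(K_X+D)$.
It follows that $K_X+D$ and $K_{X_K}+D_K$ have the same section field.
This field has transcendence degree $\kappa(X_K,K_{X_K}+D_K)$ over $K$, which
proves (2).

(3) Since $G$ is integral and $Y$ is normal, $f_*\sO_X=\sO_Y$.
For sufficiently divisible $m>0$, Theorem \ref{intro-A} gives
\[
H^0(Y,m(L-K_Y))\simeq H^0(X,m(K_{X/Y}+D))\neq0.
\]
We take $m\Delta_Y$ to be the divisor of a nonzero section.
\end{proof}

\subsection{Fibers of Kodaira dimension zero}\label{ss-root}

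The canonical cover may ramify along vertical divisors, so Theorem \ref{intro-C}
does not follow formally from Theorem \ref{intro-A}.
We compensate for this ramification by a base change.
This is possible because a Hasse form depends only on the geometric generic
fiber.

\begin{proof}[Proof of Theorem \ref{intro-C}]
We keep Notation \ref{n-fibration}.
Write $s=g\eta_0^m$ for a rational $d$-form $\eta_0$ on $X_K$.
Then $\widetilde X_K$ is the normalization of $X_K$ in $K(X)(g^{1/m})$.
Let $\rho\colon\widetilde X_K\to X_K$ be the induced morphism, and set
$y:=g^{1/m}\eta_0$.

\setcounter{step}{0}

\begin{step}\label{s-root1}
The scheme $\widetilde G$ is integral, and
$H^0(\widetilde X_K,K_{\widetilde X_K})=Ky$.
\end{step}

\begin{proof}[Proof of Step \ref{s-root1}]
Suppose that $g$ is an $l$-th power in $K(X)\otimes_K\Omega$ for a prime
$l\mid m$.
Since $l\neq p$, it is an $l$-th power in $K(X)\otimes_KK^{\mathrm{sep}}$.
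As $X_{K^{\mathrm{sep}}}$ is normal, an $l$-th root of $s$ is a nonzero section
of $(m/l)K_{X_{K^{\mathrm{sep}}}}$.
By flat base change, this contradicts the minimality of $m$.
Kummer theory now shows that $\widetilde G$ is integral.

Let $B:=\frac1m\rho^*\Div(s)$, the divisor of $y$ as a section of
$\rho^*K_{X_K}$.
The morphism $\rho$ is tamely ramified with indices at most $m$, and its
ramification divisor $B'$ is supported in $B$.
Thus
\[
K_{\widetilde X_K}\sim B+B',\qquad 0\leq B+B'\leq mB=\rho^*\Div(s).
\]
Hence $y$ is a section of $K_{\widetilde X_K}$, and
$\kappa(\widetilde X_K,K_{\widetilde X_K})=0$.
The ratio of any other section to $y$ is algebraic over $K$.
It lies in $K$ because $\widetilde G$ is integral.
\end{proof}

By Step \ref{s-root1} and Proposition \ref{p-exist}, there is
$\lambda\in\Omega^\times$ such that $\alpha:=\lambda y$ is a Hasse form of
$(\widetilde G,\sO_{\widetilde G})$.
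Set $K':=K(\lambda)$.

\begin{step}\label{s-root2}
The form $\alpha^m=\lambda^ms$ is a section of $m\pi^*K_{X/Y}$ on $X'$.
\end{step}

\begin{proof}[Proof of Step \ref{s-root2}]
Regularity is clear over the horizontal divisors of $X$.
Let $E$ be a vertical prime divisor, and take $A$, $R$, $Z$, and $\eta$ as in
Lemma \ref{l-vertical}.
Let $w$ be any extension of $\ord_E$ to the function field of $\widetilde G$.
It suffices to prove $w(\alpha/\eta)\geq0$.

Let $t$ be a uniformizer of $R$.
Set $K_1:=K(t^{1/m})\subset\Omega$ and $R_1:=R[t^{1/m}]$.
Then $R_1$ is a discrete valuation ring, dominated by the valuation ring $O$ of
$w|_\Omega$.
Let $Z_1$ be the normalization of $Z$ in $K(X)(g^{1/m},t^{1/m})$.
It is flat and projective over $R_1$.
Since $K_1/K$ is separable, its generic fiber is $\widetilde X_K\otimes_KK_1$.
The valuation ring $A_1$ of $w|_{K(Z_1)}$ is a local ring of $Z_1$ lying over
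$A$.
Theorem \ref{t-integral}, applied to $Z_1$ over $R_1$, gives
\[
\alpha\in\omega_{A_1/R_1}\otimes_{R_1}O.
\]
By Lemma \ref{l-vertical}(3), it remains to show
$\omega_{A_1/R_1}\subset A_1\cdot\omega_{A/R}$.

Let $\varpi$ and $\varpi_1$ be uniformizers of $A$ and $A_1$, so that
$w(\varpi)=1$.
The extension $K(Z_1)/K(X)$ is a Kummer extension of exponent dividing $m$.
Hence $A_1/A$ is tamely ramified, with cyclic inertia group of order dividing
$m$.
In particular, $w(\varpi_1)\geq1/m$.
If $\theta_A$ and $\theta_R$ generate $\omega_A$ and $\omega_R$, then the tame
ramification formula shows that $\omega_{A_1}$ and $\omega_{R_1}$ are generated
by $(\varpi_1/\varpi)\theta_A$ and $(t^{1/m}/t)\theta_R$, respectively.
Thus $\omega_{A_1/R_1}$ is generated by $\gamma\cdot\theta_A/\theta_R$, where
$\gamma:=(\varpi_1/\varpi)\,t^{1-1/m}$.
Since $w(t)\geq1$, we have
\[
w(\gamma)\geq\frac1m-1+\Bigl(1-\frac1m\Bigr)w(t)
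=\Bigl(1-\frac1m\Bigr)(w(t)-1)\geq0,
\]
as required.
\end{proof}

By Step \ref{s-root2}, $\kappa(X,K_{X/Y})=\kappa(X',\pi^*K_{X/Y})\geq0$.
Hence
\[
\kappa(X,K_X)\geq\kappa(X,f^*K_Y)=\kappa(Y).\qedhere
\]
\end{proof}

\end{document}
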